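\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline\partial}
\newcommand{\we}{\wedge}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\def\ka{K\"ahler}
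\def\he{Hermite-Einstein}
\def\wp{Weil-Pe\-ters\-son}
\def\ho{H\"older}
\def\psh{pluri\-sub\-har\-monic}

\begin{document}

\title[H\"older continuity of the Weil-Petersson potential]{H\"older continuity\\ of the Weil-Petersson potential\\ on compactified moduli of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the moduli space of stable vector bundles with fixed determinant on a polarized projective manifold. We prove that the Quillen metric on the determinant line bundle extends \ho\ continuously to the normalized Gieseker-Maruyama compactification. Thus the \wp\ current has \ho\ continuous local potentials, also at singular and at strictly semistable sheaves. As applications, the \wp\ volume is an intersection number, the diameter is finite, and the singularities of the current in degenerations to torsion-free sheaves are determined.

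\medskip\noindent{\scshape R\'esum\'e.}
Sur l'espace des modules des fibr\'es stables \`a d\'eterminant fix\'e sur une vari\'et\'e projective polaris\'ee, la m\'etrique de Quillen se prolonge en une m\'etrique h\"old\'erienne sur la compactification de Gieseker-Maruyama normalis\'ee. Nous en d\'eduisons le volume de Weil-Petersson, la finitude du diam\`etre et les singularit\'es du courant de Weil-Petersson.
\end{abstract}

\maketitle

\section{Introduction}
The \he\ metrics on stable vector bundles over a polarized projective manifold induce a \ka\ form on the moduli space, the \wp\ form. For bundles with fixed determinant it is the curvature of a Quillen metric. Teleman \cite{tele} extended this form as a positive current in generically stable families of vector bundles, and he asked for the Lelong numbers and the Nadel ideal of the extension. Biswas and Schumacher \cite[Section 5]{b-s} allowed degenerations to coherent sheaves. They extended the form as a closed positive current to a desingularization of a compactification of the moduli space, and the Quillen metric as a singular metric. Both results rest on upper bounds for the potentials, and do not exclude poles.

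Buchdahl and Schumacher \cite{bu-s} obtained continuous potentials on the classifying space of polystable \emph{vector bundles}. In dimension at least two that space is in general not compact, as it omits the points where curvature concentrates. The limits of the connections at such points were identified by J.~Li \cite{li}, by Greb, Sibley, Toma and Wentworth \cite{gstw}, and on \ka\ surfaces by Zhou \cite{zhou}. For the analogous problem on moduli of canonically polarized varieties, continuity of the potential is due to Song, Sturm and Wang \cite{ssw}.

Our main result, Theorem~\ref{th:main}, says that the Quillen metric extends to a \emph{\ho\ continuous} metric on the natural determinant line bundle over the whole normalized Gieseker-Maruyama compactification. It is derived from Theorem~\ref{th:local} on arbitrary families of slope semistable sheaves, in which ``\ho'' cannot be replaced by ``Lipschitz''. It follows that the \wp\ volume is an intersection number and that the diameter is finite (Corollary~\ref{co:vol}). For degenerations to torsion-free sheaves we find that the normalized current is, after a modification, the sum of an effective divisor and a current with \ho\ potentials. Its Lelong numbers are integers, positive exactly at the unstable sheaves, and the divisor determines the Nadel ideals (Theorem~\ref{th:deg}). This answers Teleman's questions for polarized manifolds and fixed determinant.

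As in \cite{tele,b-s}, the potential is the infimum of the Donaldson functional, and as in \cite{b-s} we take the initial metric from a flattening. The new estimate is that metrics within distance $R$ of the initial one realize the infimum up to $Ce^{-\alpha R}$, uniformly in the family. Its proof uses the approximation of Bando and Siu \cite{ba-siu} and Donaldson's method of restricting his functional to curves \cite{do85,do87}. We combine these with an estimate for Szeg\H o kernels and the three circles theorem. Sections \ref{se:fam} and \ref{se:don} are valid on compact \ka\ manifolds. The \ho\ estimate needs a polarization, and orbifolds are not treated.

\section{Families of sheaves and initial metrics}\label{se:fam}
Let $(X,\omega)$ be a compact connected \ka\ manifold of dimension $n\geq2$. Stability always means slope stability, and unstable means not semistable. For a $(1,1)$-form $\eta$ we write $\eta^k=\eta\we\dots\we\eta/k!$. The trace with respect to $\omega$ is $\Lambda$, and $\Delta=\Lambda\ddb$. Pull-backs are omitted from the notation.

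\begin{definition}
A \emph{family} over a complex manifold $S$ is a coherent sheaf $\cE$ on $X\times S$, locally free of rank $r\geq 1$ outside an analytic set $Z$ all of whose fibers $Z_s\subset X$ have codimension at least two. An \emph{initial metric} is a hermitian metric $H_0$ on $\cE$ outside $Z$ with the following property. Locally over $S$ there is a projective modification $\pi:Y\to X\times S$, with $Y$ smooth and $\pi$ biholomorphic outside $Z$, such that $(\cE,H_0)$ extends to a smooth hermitian holomorphic vector bundle $\wt\cE$ on $Y$.
\end{definition}

The slope and the (semi)stability of a fiber $\cE_s$ are those of its reflexive hull. An $S$-flat sheaf with torsion-free fibers is a family. Initial metrics exist locally over $S$ by flattening and resolution of singularities. They are preserved by enlarging $Z$, by tensor operations, and by base change to any manifold (resolve the main component of the fiber product). If a sequence of families $0\to\cE'\to\cE\to\cE''\to0$ is exact outside $Z$, then the induced metrics on $\cE'$ and $\cE''$ are initial (resolve the meromorphic section of the Grassmann bundle of $\wt\cE$).

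All estimates are local over $S$, which we take to be a small ball. The letters $C,N$ denote large constants and $\alpha\in(0,1)$ a small one. They may change from line to line, and they are independent of $s\in S$ unless a subscript says otherwise.

For a metric $H$ with curvature $F_H$ put
$$
G_H=\ii F_H-\frac cn\,\omega\cdot{\rm id},\qquad q(H)=-\frac12\tr(G_H\we G_H).
$$
Here $c$ is the Einstein constant of the fibers. It does not depend on $s$, because $(\Lambda^r\cE)^{\vee\vee}$ is invertible. Chern-Weil theory on a resolution gives $\int_X\tr G_{H_0}\we\omega^{n-1}=0$ on every fiber. For a family of stable vector bundles with fiberwise \he\ metric $H$, the \wp\ form is (cf.\ \cite[Proposition 4.1]{b-s})
\begin{equation}\label{eq:wp}
\omega^{WP}=\int_{X\times S/S}q(H)\we\omega^{n-1}.
\end{equation}

Let $\rho=\min(1,{\rm dist}(\cdot,Z))$ and $\ell=1-\log\rho$. There is an effective exceptional divisor on $Y$ whose negative is $\pi$-ample. Let $\psi$ be the logarithm of the squared norm of its canonical section, plus $C|s|^2$ and a constant. For suitable choices we get a \ka\ form $\omega_Y$ on $Y$ such that, where $\psi$ is finite,
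\begin{equation}\label{eq:psi}
\omega_Y=C_0\,\omega+\ddb\psi,\qquad -C\ell\leq\psi\leq0,\qquad \pm G_{H_0}\leq C_1\,\omega_Y\cdot{\rm id}.
\end{equation}
The last inequality is meant in the sense of Griffiths. The lower bound for $\psi$ is \L ojasiewicz's inequality. The same inequality for the Jacobian of $\pi$ gives, in the product metric of $X\times S$,
\begin{equation}\label{eq:poly}
|\omega_Y|+|G_{H_0}|+|\nabla G_{H_0}|\leq C\rho^{-N}.
\end{equation}
On $X\setminus Z_s$ we use the measure $\nu=(1+\Lambda\omega_Y)\,\omega^n$, which dominates $|\Lambda G_{H_0}|\,\omega^n$ up to a constant. We also use that the fibers of generic dimension of a holomorphic map have uniformly bounded volume in any compact set \cite{barlet}.

\begin{lemma}\label{le:cover}
For $0<\delta\leq1/2$ the set $\{x:\rho(x,s)\leq\delta^N\}$ lies in a union $U_\delta$ of at most $C\delta^{4-2n}$ open balls of radius $\delta$. If $U'_\delta$ is the union of the doubled balls, then
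$$
{\rm vol}(U'_\delta)\leq C\delta^4,\qquad \int_{U'_\delta}\ell\,d\nu\leq C\delta,\qquad\int_X\ell\,d\nu\leq C.
$$
\end{lemma}

\begin{proof}
Near a point of $Z$ choose coordinates $(z_1,z_2,z'')$ on $X$ such that $Z$ is finite over the $(z'',s)$-space. Then $Z\subset Z'=\{P_1=P_2=0\}$, where $P_j$ is a monic polynomial in $z_j$ with coefficients holomorphic in $(z'',s)$. If $\rho(x,s)\leq\delta^N$, then $|P_j(x,s)|\leq C\delta^N$. For large $N$ the point $x$ is therefore within $\delta/2$ of $Z'_s$. The sets $Z'_s$ have pure dimension $n-2$ and bounded volume. Lelong's lower bound for the volume in a ball gives the covering.

By \eqref{eq:psi} the restriction of $\omega_Y$ to $X\setminus Z_s$ extends to a closed positive current in the class $C_0[\omega]$. By Lelong's monotonicity, balls of radius $2\delta$ have $\nu$-measure at most $C\delta^{2n-2}$. Hence $\nu(U'_\delta)\leq C\delta^2$. Summing over $\delta=2^{-j}$ gives $\int\ell^2d\nu\leq C$, and the Cauchy-Schwarz inequality gives the rest.
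\end{proof}

\begin{lemma}\label{le:phi0}
The push-forward of $q(H_0)\we\omega^{n-1}$ from $Y$ to $S$ equals $\ddb\vp_0$ with $\vp_0$ locally \ho\ continuous.
\end{lemma}

\begin{proof}
Up to a factor, this current is the difference of the push-forwards of the closed positive forms $(C\omega_Y^2\pm q(H_0))\we\omega^{n-1}$. A subharmonic function on a domain in $\C^k$ is locally of class $C^\alpha$ if its Riesz measure on balls of radius $t$ is $O(t^{2k-2+\alpha})$. By Fubini's theorem it is therefore enough to show that
$$
\int_{X\times D_t}\omega_Y^2\we\omega^{n-1}\leq Ct^\alpha
$$
for the discs $D_t$ of radius $t$ in almost every line parallel to a coordinate axis.

The preimage in $Y$ of almost every such line is a manifold of dimension $n+1$ and of bounded volume. So $\pi_*\omega_Y^2$ defines a closed positive current of bidimension $(n-1,n-1)$ and of bounded mass on the product of $X$ and the line. Form $U_\delta$ at the center of $D_t$, with $t\leq\delta^N/2$. By monotonicity $U_\delta\times D_t$ contributes at most $C\delta^{4-2n}\delta^{2n-2}=C\delta^2$. By \eqref{eq:poly} its complement contributes at most $Ct^2\delta^{-N'}$ for some $N'$. Now let $\delta$ be a small power of $t$.
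\end{proof}

\section{The Donaldson functional in families}\label{se:don}
We recall the formalism of \cite{do85} and \cite[Sections 3 and 5]{simpson}. Write metrics as $H=H_0e^\sigma$ with $\sigma$ self-adjoint, and let $|\sigma|$ be the operator norm. The Bott-Chern form $b(\sigma)=\int_0^1\tr(\sigma G_{H_0e^{t\sigma}})\,dt$ satisfies
\begin{equation}\label{eq:bc}
\ddb\, b(\sigma)=q(H)-q(H_0).
\end{equation}
With respect to any \ka\ metric, the functions $u_\pm=\log\tr e^{\pm\sigma}$ satisfy
\begin{equation}\label{eq:sub}
\Delta u_\pm\geq-|\Lambda G_{H_0}|-|\Lambda G_H|.
\end{equation}
Let $\sigma$ be smooth on $X\setminus Z_s$ with $|\sigma|=O(\ell)$. The Donaldson functional, with values in $(-\infty,\infty]$, is
\begin{equation}\label{eq:M}
\begin{gathered}
M_s(\sigma)=\int_X\tr(\sigma\Lambda G_{H_0})\,\omega^n+Q_s(\sigma),\\
Q_s(\sigma)=\int_X\sum_{i,j}|(\db\sigma)_{ij}|^2\,\Psi(x_i-x_j)\,\omega^n,\qquad\Psi(x)=\frac{e^x-x-1}{x^2}.
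\end{gathered}
\end{equation}
Here the $x_i$ are the eigenvalues of $\sigma$, and components refer to an orthonormal eigenbasis. If $\sigma$ has compact support, or is smooth on a resolution of the fiber, then $M_s(\sigma)=\int b(\sigma)\we\omega^{n-1}$. In that case the functional is additive under successive changes of metric, and it is convex along $t\mapsto t\sigma$, so that
\begin{equation}\label{eq:convex}
\int\tr(\sigma G_{H_0})\we\omega^{n-1}\leq M_s(\sigma)\leq\int\tr(\sigma G_H)\we\omega^{n-1}.
\end{equation}

We will use the \ka\ forms $\omega_\ep=\omega+\ep\omega_Y$ on $Y$, with operators $\Lambda_\ep$ and $\Delta_\ep$. A smooth $n$-dimensional fiber $Y_s$ is connected, hence a modification of $X$, and $\ell$ is integrable on it. The integrand of $Q_s$ is the product of $\omega^{n-1}$ and a semipositive $(1,1)$-form, so it increases when $\omega$ is replaced by $\omega_\ep$. Thus, for $\sigma$ smooth on $Y_s$ with $|\sigma|\leq R+a\ell$,
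\begin{equation}\label{eq:Meps}
M^\ep_s(\sigma):=\int_{Y_s}b(\sigma)\we\omega_\ep^{n-1}\geq M_s(\sigma)-C_s\,\ep\,(R+a).
\end{equation}

\begin{definition}
For $R\geq0$ let $m_R(s)$ be the infimum of $M_s(\sigma)$ over all smooth $\sigma$ with compact support in $X\setminus Z_s$ and $|\sigma|\leq R$. We put
$$
m=\lim_{R\to\infty}m_R,\qquad\vp=\vp_0+m,
$$
and call $\vp$ the \emph{\wp\ potential}.
\end{definition}
Note that $-CR\leq m_R\leq0$ and that $m_R$ decreases in $R$.

\begin{lemma}\label{le:cut}
{\rm (i)} If $\sigma$ is smooth on $X\setminus Z_s$ with $|\sigma|\leq R+a\ell$, then for $0<\delta\leq1/2$
$$
m_{R'}(s)\leq M_s(\sigma)+C(1+R+a)^2\delta^{1/2},\qquad R'=R+a(1-N\log\delta).
$$
{\rm (ii)} We have $|m_R(s)-m_R(s')|\leq Ce^{3R}|s-s'|^\alpha$.
\end{lemma}

\begin{proof}
(i) We may assume $M_s(\sigma)\leq0$. Then $Q_s(\sigma)\leq C(R+a)$ by Lemma~\ref{le:cover}. Choose a smooth $\chi:X\to[0,1]$, equal to $0$ on $U_\delta$ and to $1$ outside $U'_\delta$, with $|d\chi|\leq C/\delta$. Then $|\chi\sigma|\leq R'$. We have $\chi^2\Psi(\chi x)\leq\Psi(x)$, and $\sigma\db\chi$ is diagonal. The triangle inequality gives
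$$
Q_s(\chi\sigma)^{1/2}\leq Q_s(\sigma)^{1/2}+C\|\sigma\db\chi\|_{L^2}\leq Q_s(\sigma)^{1/2}+CR'\delta.
$$
The linear term in \eqref{eq:M} changes by at most $C(R+a)\delta$. This proves the bound for $M_s(\chi\sigma)$.

(ii) Let $\sigma$ be as in (i) with $a=0$, and let $|s-s'|=\delta^{N'}$ with $N'$ large. On $(X\setminus U_\delta)\times[s,s']$ we have $\rho\geq\delta^N/2$. Parallel transport for $H_0$ identifies the two fibers isometrically over $X\setminus U_\delta$. By \eqref{eq:poly} their operators $\db$, and their tensors $\Lambda G_{H_0}$, differ by at most $C\delta$. Since $\Psi(x)\leq e^{2R}$ for $|x|\leq2R$, we get
$$
M_{s'}(\chi\sigma)\leq M_s(\chi\sigma)+Ce^{3R}\delta\leq M_s(\sigma)+Ce^{3R}\delta^{1/2}.
$$
Take the infimum, and exchange $s$ and $s'$.
\end{proof}

By (i) with $a=0$ and $\delta\to0$, the support condition in the definition of $m_R$ can be dropped. In particular $m_R$ does not change when $Z$ is enlarged. It is also compatible with base change.

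\begin{lemma}\label{le:bounds}
{\rm (i)} The second fundamental form $\beta$ of an exact sequence of families $0\to\cE'\to\cE\to\cE''\to0$, taken for an initial metric on $\cE$, satisfies $\|\beta\|_{L^2}\leq C$ on every fiber.

{\rm (ii)} If $H_0e^\sigma$ is a second initial metric, then $|\sigma|\leq C\ell$, and $|M_s(\sigma)|\leq C$ for all $s$ with $Z_s=\emptyset$.
\end{lemma}

\begin{proof}
By the Gauss-Codazzi equation $|\beta|^2$ is bounded by the mean curvatures of $\cE$ and $\cE'$, whose $L^1$-norms are bounded by Lemma~\ref{le:cover}. In (ii), the two bundles on a common modification are meromorphically isomorphic, since their direct images have the same reflexive hull. Hence $|\sigma|\leq C\ell$. Now use \eqref{eq:convex} and Lemma~\ref{le:cover}.
\end{proof}

The next statement extends \cite[Theorem 1.4]{tele} to families in which no fiber need be locally free or stable. It is an analytic counterpart of Moriwaki's relative Bogomolov inequality \cite{moriwaki}. Filling in a loop of metrics by a Dirichlet problem is an idea from \cite{c-s,do92}. We use Donaldson's theorem \cite[Theorem 1]{do92}: on a holomorphic bundle over a compact \ka\ manifold with nonempty boundary, every metric over the boundary extends to a smooth metric with $\Lambda F=0$.

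\begin{proposition}\label{pr:psh}
The function $\vp$ is \psh\ or identically $-\infty$. It equals $-\infty$ wherever $\cE_s$ is unstable. Where $Z_s=\emptyset$ and $\cE_s$ is stable, $\ddb\vp=\omega^{WP}$.
\end{proposition}

\begin{proof}
The last claim follows from \eqref{eq:wp} and \eqref{eq:bc}, since \he\ metrics minimize $M_s$. If $\Pi$ is the orthogonal projection onto a subsheaf of larger slope, then, after enlarging $Z_s$,
$$
M_s(-t\Pi)=-t\Big(\int_X\tr(\Pi\Lambda G_{H_0})\,\omega^n-\|\beta\|^2\Big)+(e^{-t}-1)\|\beta\|^2.
$$
The bracket is positive by the Chern-Weil formula, so $m(s)=-\infty$.

By Lemma~\ref{le:cut} the function $\vp$ is upper semicontinuous. We prove the mean value inequality on a closed disc $\{s+tv:|t|\leq1\}$. Fix $R$ and $\eta>0$. There is a smooth $\tau$, with compact support in $(X\times S)\setminus Z$ and $|\tau|\leq R$, such that the mean of $M(\tau)$ over the boundary circle is less than the mean of $m_R+\eta$. Indeed, an almost minimizing endomorphism at one point remains so nearby. We multiply finitely many of these by cut-off functions of $s$ which have disjoint supports and whose sum is $1$ on most of the circle. By convexity $M(\chi\sigma)\leq\chi M(\sigma)$ for $\chi\in[0,1]$.

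Replace $s$ by a nearby point $s'$. For almost all $s'$ the preimage $Y'\subset Y$ of the disc is a compact $(n+1)$-dimensional manifold with boundary, the center and all boundary points are regular values on $Y'$, and the equation for $\vp_0$ in Lemma~\ref{le:phi0} restricts to the disc. Donaldson's theorem and a conformal change give $H_\ep=H_0e^{\sigma_\ep}$ on $Y'$ with
$$
\Lambda_\ep G_{H_\ep}=0,\qquad\sigma_\ep=\tau\ \text{ on }\partial Y'.
$$
Since $\omega$ has rank at most $n$, we have $\Lambda_\ep\omega\leq n$, and hence $\Lambda_\ep\omega_Y\geq1/\ep$. By \eqref{eq:psi}, $\Delta_\ep\psi\geq\frac12\Lambda_\ep\omega_Y$ for small $\ep$. So $u_\pm+2C_1\psi$ is subharmonic by \eqref{eq:sub}. The maximum principle gives
\begin{equation}\label{eq:dir}
|\sigma_\ep|\leq R+a\ell,
\end{equation}
with $a$ independent of $\ep$ and $s'$.

As $G_{H_\ep}$ is primitive, $q(H_\ep)\we\omega_\ep^{n-1}\geq0$. Hence \eqref{eq:bc} and Jensen's formula give
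$$
M^\ep_{s'}(\sigma_\ep)\leq\int_0^{2\pi}M^\ep_{s'+e^{\ii\theta}v}(\tau)\,\frac{d\theta}{2\pi}+\frac1\pi\int_{Y'}\log\frac1{|t|}\;q(H_0)\we\omega_\ep^{n-1}.
$$
For $\ep\to0$ the right side tends to the mean of $\vp_0+M(\tau)$ over the circle, minus $\vp_0(s')$. By \eqref{eq:Meps}, \eqref{eq:dir} and Lemma~\ref{le:cut}(i), the lower limit of the left side is at least $m_{R'}(s')-\eta$, with $R'$ independent of $s'$. Since $\vp_0$ and $m_{R'}$ are continuous, we can let $s'\to s$. Thus $\vp(s)$ is at most the mean of $\vp_0+m_R+2\eta$. Finally let $\eta\to0$ and $R\to\infty$.
\end{proof}

\section{Determinant line bundles}
From now on $\omega=c_1(L,h_L)$ for a hermitian ample line bundle $L$. Let $\cM$ be the reduced moduli space of stable vector bundles of rank $r$ with fixed determinant and Chern classes. Let $\cM^{GM}$ be its closure in the projective moduli space of Gieseker semistable sheaves \cite[Chapter 4]{h-l}. It is the good quotient by a general linear group of an invariant subvariety $\cR$ of a Quot scheme, and $\cR$ is closed in the semistable locus.

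\subsection{The Quillen metric for flat families}
Let $\cE$ be an $S$-flat coherent sheaf on $X\times S$ of rank $r$. Locally over $S$ it has a finite resolution $\cE_\bullet$ by vector bundles. With $\xi=(L-L^{-1})^{\otimes(n-1)}$ put
$$
\lambda(\cE)=\Big(\det R\,{\rm pr}_{S*}\big((\Hom(\cE_\bullet,\cE_\bullet)-\cO^{r^2})\otimes\xi\big)\Big)^{-1}.
$$
This line bundle is independent of the resolution, compatible with base change, and unchanged when $\cE$ is twisted by a line bundle from $S$.

It descends from $\cR$ to a line bundle $\lambda$ on $\cM^{GM}$. By Kempf's lemma \cite[Theorem 4.2.15]{h-l} we must check that the automorphism group of a Gieseker polystable sheaf $E$ acts trivially on the fiber. This group is a product of general linear groups, so it suffices to consider the scalars on a summand $E'$ of $E=E'\oplus E''$. Their weight is $\pm(\chi(E',E''\otimes\xi)-\chi(E'',E'\otimes\xi))$. Now ${\rm ch}(\xi)$ is a multiple of $[\omega^{n-1}]$, and $E'$, $E''$ have equal slopes. So the weight vanishes by Riemann-Roch.

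Over $\cM$ this is the line bundle of \cite[Section 4]{b-s}. The \he\ metrics induce the Quillen metric $h^Q$ on it, and the curvature formula of \cite{bgs} reads
\begin{equation}\label{eq:gamma}
c_1(\lambda,h^Q)=\gamma\,\omega^{WP},\qquad\gamma=\frac{2^{n-2}(n-1)!\,r}{\pi^2}.
\end{equation}
We also need the anomaly formulas \cite[Theorems 0.2 and 0.3]{bgs}. For a change of metric on a bundle, and for an exact sequence of hermitian bundles, the logarithm of the ratio of the Quillen metrics is the integral over $X$ of the Todd form times the Bott-Chern form of the Chern character.

\begin{proposition}\label{pr:quillen}
Let $S$ be a connected manifold and $\cE$ a flat family of torsion-free sheaves. Assume that the Zariski open set $S'$ of stable locally free fibers is nonempty, and that these fibers belong to $\cM$. Let $e$ be a local frame of $\lambda(\cE)$ on $S$. Then $-\log\|e\|^2_{h^Q}-2\pi\gamma\vp$ extends from $S'$ as a pluriharmonic function.
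\end{proposition}

\begin{proof}
Take for $Z$ the set where $\cE$ is not locally free. The function is pluriharmonic on $S'$ by \eqref{eq:gamma} and Proposition~\ref{pr:psh}. It suffices to show that it is bounded near each point of $S$.

Smooth metrics on the terms of $\Hom(\cE_\bullet,\cE_\bullet)$ give a smooth Quillen metric on $\lambda(\cE)$ over $S$. Outside $Z$ the only cohomology of this complex is $\End\cE$, and its kernels and images are families. Over $S'$ we can therefore pass from this Quillen metric to the one defined by $(\End\cE,H_0)$ in finitely many steps of two kinds: short exact sequences with induced initial metrics, and changes between initial metrics.

Because of the factor ${\rm ch}(\xi)$, only the components of type $(0,0)$ and $(1,1)$ of the Bott-Chern forms contribute. For a step of the first kind they are $0$ and a multiple of $\tr(\beta\we\beta^*)$. For one of the second kind they are linear combinations of $\tr\sigma$, $\tr\sigma\cdot\omega$ and $b(\sigma)$. All these contributions are bounded by Lemmas \ref{le:cover} and \ref{le:bounds}.

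Finally pass from $H_0$ to the \he\ metric $H_0e^\sigma$. The identity $\tr({\rm ad}\,\sigma\;{\rm ad}\,G)=2r\tr(\sigma G)-2\tr\sigma\tr G$ shows that $-\log\|e\|^2$ changes by
$$
2\pi\gamma\big(m(s)-\tfrac1rM_s^{\det}(\tr\sigma)\big),
$$
where $M^{\det}$ is the functional of $\det\cE$. Locally over $S$ the bundle $\det\cE$ is pulled back from $X$. So is its \he\ metric, up to a factor depending only on $s$, which does not affect $M^{\det}$. Hence $M^{\det}_s(\tr\sigma)$ is bounded by Lemma~\ref{le:bounds}(ii). Since $\vp_0$ is bounded, the claim follows.
\end{proof}

\subsection{Szeg\H o kernels on curves}
Let $V$ and $W\neq0$ be vector bundles on a smooth connected projective curve $\Sigma$ with
\begin{equation}\label{eq:acyclic}
H^0(V\otimes W)=H^1(V\otimes W)=0.
\end{equation}
By Faltings' theorem \cite{faltings} such a $W$ exists whenever $V$ is semistable. For $y\in\Sigma$ the evaluation $H^0(V\otimes W(y))\to V_y\otimes W(y)_y$ is bijective. Its inverse, followed by evaluation at $z\neq y$, is the Szeg\H o kernel $V_y\otimes W(y)_y\to V_z\otimes W_z$ (cf.\ \cite{bz-b}). Contracting it with a vector of $W(y)_y$ and a covector of $W_z$ gives a map $V_y\to V_z$, which we call a \emph{link}. A \emph{word} at $x$ is a composition of links from $x$ to $x$, the identity included.

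\begin{lemma}\label{le:burnside}
If $V$ is stable, the words at $x$ span $\End(V_x)$. If $F\subset V$ is a subbundle with the slope of $V$, then all words preserve $F_x$.
\end{lemma}

\begin{proof}
In the second case $F\otimes W$ has no sections and Euler characteristic zero. So it satisfies \eqref{eq:acyclic}, and the Szeg\H o kernel of $V$ restricts to that of $F$.

Let $V$ be stable. The words span an algebra. By Burnside's theorem it suffices to show that an invariant subspace $U_x\neq0$ equals $V_x$. Let $U_y$ be the span of the images of $U_x$ under compositions of links from $x$ to $y$. Let $\Gamma_y\subset H^0(V\otimes W(y))$ consist of the sections whose value at $y$ lies in $U_y\otimes W(y)_y$. At each $z\neq y$ they take values in $U_z\otimes W_z$.

Let $F$ be the smallest subbundle with $\Gamma_y\subset H^0(F\otimes W(y))$ for all $y$. Then $U_y\subset F_y$ for all $y$. Equality holds for all but finitely many $y$, since $F$ is generically spanned by contractions of finitely many of these sections. Let $D$ be a sum of $j\gg0$ general points. The subspace $\bigoplus_{y\in D}\Gamma_y$ of $H^0(F\otimes W(D))$ has dimension $j\rk(F\otimes W)$, and $H^1(F\otimes W(D))=0$. So $\chi(F\otimes W)\geq0$, and stability forces $F=V$. The subspace is then all of $H^0(V\otimes W(D))$, which generates the fiber at $x$. Hence $U_x=V_x$.
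\end{proof}

Now let $H_0$ be a metric on $V$. We define $G_H$ and $b(\sigma)$ as before, using a \ka\ form on $\Sigma$ for which $\int_\Sigma\tr G_{H_0}=0$.

\begin{lemma}\label{le:szego}
Let $w$ be a word. If $H=H_0e^\sigma$ satisfies $\|G_H\|_{L^2(\Sigma)}\leq K$, then
$$
\log|w|_H\leq k\max\Big(0,\int_\Sigma b(\sigma)\Big)+C_K.
$$
The constant $k$ depends only on $\rk W$ and the length of $w$. The constant $C_K$ is locally uniform when $\Sigma,V,H_0,W,w$ vary in a smooth family.
\end{lemma}

\begin{proof}
Cover $\Sigma$ by finitely many coordinate discs. On each of them take the flat metric with the boundary values of $H$. The Green function of a disc is square integrable, so by \eqref{eq:sub} this metric lies between $C_K^{-1}H$ and $C_KH$. It has a holomorphic unitary frame. The transition matrices of these frames are bounded, and so are their derivatives on smaller discs. Patching the flat metrics with a fixed partition of unity gives a metric $H'$, comparable with $H$, whose curvature is bounded with all derivatives in terms of $K$. By additivity and \eqref{eq:convex} the functionals of $H$ and $H'$ differ by at most $C_K$. We may therefore replace $H$ by $H'$.

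Choose a metric on $W$ with
$$
\frac{\tr\ii F_W}{\rk W}+\frac12\ii F_{T\Sigma}=-\frac cn\,\omega.
$$
This is achieved by a conformal change, since $\chi(V\otimes W)=0$. Let $\Box_H=\db^*\db$ on $V\otimes W$, with lowest eigenvalue $\kappa_1>0$. The anomaly formula becomes
$$
\log\det\Box_H=\log\det\Box_{H_0}-\frac{\rk W}{2\pi}\int_\Sigma b(\sigma).
$$
In $\log\det\Box_H=-\zeta'(0)$ the contribution of the heat kernel for $t\leq1$ is bounded, because of the curvature bounds. Hence
$$
\log\det\Box_H\leq C_K-\int_1^\infty e^{-t\kappa_1}\frac{dt}t\leq C_K+\log\kappa_1.
$$
Together these give $-\log\kappa_1\leq\frac{\rk W}{2\pi}\int_\Sigma b(\sigma)+C_K$.

A section with a given simple pole at $y$ is $\chi v-\db^{-1}(v\,\db\chi)$. Here $v$ is a local section with that pole, constant in one of the frames up to the pole factor, and $\chi$ is a cut-off function. The norm of $\db^{-1}$ is $\kappa_1^{-1/2}$. By the mean value inequality each link of $w$ has $H$-norm at most $C_K(1+\kappa_1^{-1/2})$. Multiplying these bounds proves the lemma.
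\end{proof}

\section{Regularity of the \wp\ current}
Let $\ol\cM$ be the normalization of $\cM^{GM}$. \ho\ continuity on a complex space refers to local embeddings. The following theorem sharpens the extension theorems of \cite[Section 5]{b-s}.

\begin{theorem}\label{th:main}
The Quillen metric extends to a \ho\ continuous hermitian metric on the line bundle $\lambda$ over $\ol\cM$, with \psh\ local weights. In particular $\omega^{WP}$ extends to $\ol\cM$ as a closed positive current in the class $\gamma^{-1}c_1(\lambda)$, with \ho\ continuous local potentials.
\end{theorem}

In view of Proposition~\ref{pr:quillen}, the essential point is the following local statement.

\begin{theorem}\label{th:local}
Let $\cE$ be a family with an initial metric, all of whose fibers are semistable. Then on each compact subset of $S$ there are $C,\alpha>0$ such that
\begin{equation}\label{eq:exp}
0\leq m_R(s)-m(s)\leq Ce^{-\alpha R}\qquad\text{for all }R\geq0.
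\end{equation}
The \wp\ potential $\vp$ is finite and locally \ho\ continuous.
\end{theorem}

We first prove \eqref{eq:exp} for generically stable families, in a range of $R$ that shrinks near an analytic subset. An induction on the rank and on $\dim S$ then removes both restrictions.

\begin{remark}{\rm
The \ho\ exponent in Theorem~\ref{th:local} cannot be chosen independently of the rank. On an abelian variety with a flat metric, give the trivial hermitian bundle the operator $\db+A(s)\,d\ol z^1$, where $A(s)$ is the companion matrix of $x^r-s$. Up to a common factor, $\vp_0=\|A\|^2$ and $M_s(\sigma)=\|e^{\sigma/2}Ae^{-\sigma/2}\|^2-\|A\|^2$ for constant $\sigma$, in the Hilbert-Schmidt norm. For $s\neq0$ a constant metric that makes $A$ normal is flat, hence minimizing. So $\vp$ is a positive multiple of $|s|^{2/r}$.}
\end{remark}

\subsection{Generically stable families}
\begin{proposition}\label{pr:generic}
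Let $S$ be a ball over which all fibers are semistable and some fiber $\cE_{s_1}$ is stable. Near any $s_0\in S$ there is a holomorphic function $f\not\equiv0$ such that
$$
m_R(s)-m(s)\leq Ce^{-\alpha R}\quad\text{if }f(s)\neq0\text{ and }R\geq C(1+|\log|f(s)||).
$$
\end{proposition}

\begin{proof}
\emph{Step 1: the function $f$.} By the Mehta-Ramanathan theorems \cite[Theorems 7.2.1 and 7.2.8]{h-l} there is a smooth complete intersection curve $\Sigma$ of very ample multiples of $L$, disjoint from $Z_{s_0}\cup Z_{s_1}$, on which $\cE_{s_0}$ is semistable and $\cE_{s_1}$ is stable. Choose $W$ satisfying \eqref{eq:acyclic} for the direct sum of the two restrictions. Fix $x_0\in\Sigma$. By Lemma~\ref{le:burnside} there are words $w_1,\dots,w_{r^2}$ at $x_0$ that form a basis of the endomorphisms of the fiber of $\cE_{s_1}$ at $x_0$.

Consider the manifold of tuples $p$ consisting of $n-1$ hypersurfaces from these linear systems and a point $x(p)$ of their intersection $\Sigma_p$. Let $P$ be a small coordinate ball in it, centered at the tuple $p_0$ that gives $(\Sigma,x_0)$. The bundle $W$ extends to the curves $\Sigma_p$, since deformations of bundles on curves are unobstructed. Extend holomorphically the points, vectors and covectors that define the $w_j$. The determinant of an endomorphism algebra is canonically trivial, so
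$$
f(s,p)=w_1(s,p)\we\dots\we w_{r^2}(s,p)
$$
is a holomorphic function near $(s_0,p_0)$. Moreover $f(\cdot,p_0)$ is holomorphic on the set of all $s$ for which $\Sigma\cap Z_s=\emptyset$ and \eqref{eq:acyclic} holds. This set is connected and contains $s_0$ and $s_1$. Hence $f(\cdot,p_0)\not\equiv0$ near $s_0$.

If $\cE_s$ is not stable, a proper subsheaf of the same slope restricts to a subbundle on the general $\Sigma_p$. Then $f(s,\cdot)\equiv0$ by Lemma~\ref{le:burnside}. Let $f(s)$ be the product of $f(s,p_0)$ and a nonzero holomorphic function vanishing on the critical values of $Y\to S$. From now on $s$ is close to $s_0$ and $f(s)\neq0$. Thus $Y_s$ is smooth and $\cE_s$ is stable.

\emph{Step 2: \he\ metrics on $Y_s$.} The bundle $\wt\cE|_{Y_s}$ is $\omega_\ep$-stable for small $\ep$. Indeed, the $\omega$-slopes of its subsheaves of smaller rank lie in a discrete set below its own slope. Passing to $\omega_\ep$ raises them by at most $C\ep$, because curvature decreases in subsheaves. By the theorem of Uhlenbeck and Yau \cite{u-y} and a conformal change, there is $H=H_0e^\sigma$ on $Y_s$ with $\Lambda_\ep G_H=c_\ep\,{\rm id}$, where $c_\ep=O(\ep)$ is a constant. It minimizes $M_s^\ep(\sigma)-c_\ep\int\tr\sigma\,\omega_\ep^n$. The Chern-Weil identity gives
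\begin{equation}\label{eq:L2}
\int_{Y_s}|G_H|_\ep^2\,\omega_\ep^n=rc_\ep^2\int_{Y_s}\omega_\ep^n+2\int_{Y_s}q(H_0)\we\omega_\ep^{n-2}\leq C,
\end{equation}
since the $\omega_Y$-volume of the smooth fibers is constant.

\emph{Step 3: a pointwise bound.} Fix a coordinate ball $B$ about $x_0$ such that $4B$ stays away from $Z_s$ for $s$ near $s_0$, and shrink $P$ so that $x(P)\subset B$. Choose $h\in C^\infty(X)$ with $\Delta h=2$ outside $B$. Put $C_2=1+(C_1+1)nC_0$ and
$$
v_\pm=u_\pm+(C_1+1)\psi+C_2h.
$$
By \eqref{eq:psi} and \eqref{eq:sub},
$$
\Delta_\ep v_\pm\geq\Lambda_\ep\omega_Y+C_2(\Delta_\ep h-1),\qquad|\Delta_\ep h|\leq C.
$$
Let $\ep$ be small. Where $\Lambda_\ep\omega_Y\geq\ep^{-1/2}$, the right side is positive. At all other points $(1-\ep^{1/2})\,\omega_\ep\leq\omega\leq\omega_\ep$, so that $\Delta_\ep h\geq1$ outside $B$. Hence $v_\pm$ is subharmonic outside $B$ and attains its maximum on $\ol B$.

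Add a constant to $\sigma$ so that the two maxima have a common value $R_\ep$. On $4B$ the operators $\Delta_\ep$ are uniformly elliptic and $\Delta_\ep v_\pm\geq-C$. We apply the weak Harnack inequality \cite[Theorem 8.18]{g-t} to $R_\ep-v_\pm\geq 0$. Altogether, with a uniform constant $a$,
\begin{equation}\label{eq:harnack}
|\sigma|\leq R_\ep+a\ell,\qquad\int_B|u_\pm-R_\ep|\,\omega^n\leq C.
\end{equation}
As $u_++u_-\geq0$, we can arrange $R_\ep\geq1$ by adding a fixed constant to $h$. The minimizing property and \eqref{eq:Meps} give, for every $\tau$ with compact support in $X\setminus Z_s$,
\begin{equation}\label{eq:min}
M_s(\sigma)\leq M_s(\tau)+C_{s,\tau}\,\ep R_\ep.
\end{equation}

\emph{Step 4: choice of a curve.} Let $\mu$ be a smooth radial probability measure with compact support in $P$. The map from $\{(p,y):y\in\Sigma_p\}$ to $X$ is a submersion. So $\int[\Sigma_p]\,d\mu(p)$ is a smooth closed form. By the $\partial\db$-lemma it equals $d_0\,\omega^{n-1}+\ddb\Gamma$, with a constant $d_0>0$ and a smooth form $\Gamma$ on $X$. Put $M_p=\int_{\Sigma_p}b(\sigma)$. Since $|\Gamma|_\ep\leq C$, we get from \eqref{eq:bc}, \eqref{eq:L2} and \eqref{eq:min} with $\tau=0$ that
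$$
\int_PM_p\,d\mu=d_0M_s(\sigma)+\int_{Y_s}\Gamma\we(q(H)-q(H_0))\leq C+C_s\ep R_\ep.
$$
On the other hand $M_p\geq-CR_\ep$ for all $p$, by \eqref{eq:convex} and \eqref{eq:harnack}.

The function $\log|f(s,\cdot)|$ is \psh\ and bounded above, and its $\mu$-mean is at least $\log|f(s)|-C$. Let $0<\eta<1/2$. We apply Chebyshev's inequality to this function, to \eqref{eq:L2} and to \eqref{eq:harnack}. Outside a set of $\mu$-measure $\eta$ we then have
\begin{equation}\label{eq:good}
\begin{gathered}
\|G_H\|_{L^2(\Sigma_p)}\leq C_\eta,\qquad(u_++u_-)(x(p))\geq2R_\ep-C_\eta,\\
-\log|f(s,p)|\leq C_\eta(1+|\log|f(s)||).
\end{gathered}
\end{equation}
By the two bounds for $M_p$, one of these $p$ also satisfies
\begin{equation}\label{eq:Mp}
M_p\leq C+(C\eta+C_s\ep)R_\ep,
\end{equation}
where $C$ does not depend on $\eta$.

\emph{Step 5: the bound for $R_\ep$.} At $x(p)$ consider the rank one endomorphism of $H_0$-norm one that maps a lowest unit eigenvector of $\sigma$ to a highest one. Its $H$-norm is at least $r^{-1}e^{(u_++u_-)/2}$. By Cramer's rule its coefficients in the basis $w_j(s,p)$ are at most $C/|f(s,p)|$. So Lemma~\ref{le:szego}, \eqref{eq:good} and \eqref{eq:Mp} give
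$$
R_\ep\leq k(C\eta+C_s\ep)R_\ep+C_\eta(1+|\log|f(s)||).
$$
The constant $k$ does not depend on the curvature bound, and hence not on $\eta$. Fix $\eta$ with $kC\eta\leq1/4$. For all $\ep$ that are small in terms of $s$, we conclude that
$$
R_\ep\leq R(s):=C(1+|\log|f(s)||).
$$
Now insert \eqref{eq:harnack} and \eqref{eq:min} into Lemma~\ref{le:cut}(i), let $\ep\to0$, and take the infimum over $\tau$. The result is
$$
m_{R(s)+a(1-N\log\delta)}(s)\leq m(s)+CR(s)^2\delta^{1/2}.
$$
For $R\geq CR(s)$ choose $\delta$ with $a(1-N\log\delta)=R/2$. The proposition follows.
\end{proof}

\subsection{\ho\ continuity of the potential}
\begin{proof}[Proof of Theorem~\ref{th:local}]
The \ho\ continuity follows from \eqref{eq:exp} and Lemmas \ref{le:phi0} and \ref{le:cut}(ii), if $e^{-R}$ is taken to be a small power of $|s-s'|$. We prove \eqref{eq:exp} by induction on $(r,\dim S)$ in lexicographic order. It is local on $S$, and it can be checked after a proper surjective base change. Let $S$ be a ball about $s_0$.

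\emph{Case 1: no fiber is stable.} Every $\cE_s$ has a quotient of smaller positive rank and the same slope. The relative Quot spaces of $\cE$ with fixed Hilbert polynomial are proper over $S$, and there are countably many of them. By the theorems of Remmert and Baire, one that parameterizes such quotients maps onto $S$. After base change to its desingularization we have an exact sequence $0\to\cE'\to\cE\to\cE''\to0$ with $\cE''$ flat.

By semistability, $\cE''_s$ modulo torsion has slope at least that of $\cE''_s$. So the torsion of $\cE''_s$ is supported in codimension at least two. By flatness $\cE''$ is locally free wherever its fibers are. After enlarging $Z$, both $\cE'$ and $\cE''$ are therefore families of semistable sheaves of the same slope. The induction hypothesis applies to them, with the induced initial metrics. We mark their functionals by primes.

Donaldson's formula for extensions \cite[Proposition 7]{do85} says that, for $\sigma$ with compact support,
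\begin{equation}\label{eq:ext}
M_s(\sigma)=M'_s(\sigma')+M''_s(\sigma'')+\|\beta_H\|_H^2-\|\beta\|^2.
\end{equation}
Here $\sigma'$ and $\sigma''$ describe the metrics induced by $H=H_0e^\sigma$, and $\beta_H$, $\beta$ are the second fundamental forms for $H$, $H_0$. Hence $m\geq m'+m''-\|\beta\|^2$.

Conversely, let $\sigma',\sigma''$ have compact support and norm at most $R$. In the $H_0$-orthogonal splitting put $\sigma=(\sigma'-3R)\oplus\sigma''$. Subtracting a constant does not change $M'_s$. So \eqref{eq:M} and the Gauss-Codazzi equations give
$$
M_s(\sigma)=M'_s(\sigma')+M''_s(\sigma'')+\int_X\sum_{i,j}|\beta_{ij}|^2\big(e^{x'_i-x''_j-3R}-1\big)\,\omega^n.
$$
By the remark after Lemma~\ref{le:cut}, $m_{4R}\leq m'_R+m''_R+(e^{-R}-1)\|\beta\|^2$. Therefore
$$
m_{4R}-m\leq(m'_R-m')+(m''_R-m'')+e^{-R}\|\beta\|^2,
$$
and \eqref{eq:exp} follows from Lemma~\ref{le:bounds}(i).

\emph{Case 2: some fiber is stable.} Let $A=\{f=0\}$, with $f$ from Proposition~\ref{pr:generic}. If $s_0\notin A$, that proposition and the bound $m_R\geq-CR$ give \eqref{eq:exp}. Let $s_0\in A$. By induction, applied to a desingularization of $A$, the estimate \eqref{eq:exp} holds on $A$ near $s_0$.

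Let $s\notin A$ be close to $s_0$, let $s^*\in A$ be a nearest point, and put $d=|s-s^*|<1/2$. By \L ojasiewicz's inequality and Proposition~\ref{pr:generic},
\begin{equation}\label{eq:largeR}
m_R(s)-m(s)\leq Ce^{-\alpha R}\qquad\text{for }R\geq C_3\log(1/d).
\end{equation}
For $z=s$ or $z=s^*$, and for any $s'$ and $R$, Lemmas \ref{le:phi0} and \ref{le:cut} give
$$
\vp(s')\leq\vp_0(s')+m_R(s')\leq\vp(z)+(m_R-m)(z)+Ce^{3R}|s'-z|^\alpha.
$$
For $z=s^*$ let $R$ be a small multiple of $\log(1/d)$. For $z=s$ let $R=C_3\log(1/d)$. After adjusting $\alpha$ and $N$ we obtain
$$
\sup_{|s'-s|\leq2d}\vp(s')\leq\vp(s^*)+Cd^\alpha,\qquad\sup_{|s'-s|\leq d^N}\vp(s')\leq\vp(s)+Cd^\alpha.
$$
By Proposition~\ref{pr:psh} the supremum of $\vp$ over the ball of radius $t$ about $s$ is convex in $\log t$. For $t=d$ it is at least $\vp(s^*)$. With $\theta=\log2/\log(2d^{1-N})$ this yields
$$
\vp(s^*)\leq\theta\,\vp(s)+(1-\theta)\,\vp(s^*)+Cd^\alpha.
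$$
Hence $\vp(s^*)-\vp(s)\leq Cd^\alpha\log(1/d)$, and so $m(s^*)-m(s)\leq Cd^{\alpha/2}$. For any $R'$ it follows that
\begin{align*}
(m_{R'}-m)(s)&\leq|m_{R'}(s)-m_{R'}(s^*)|+(m_{R'}-m)(s^*)+Cd^{\alpha/2}\\
&\leq Ce^{3R'}d^{\alpha/2}+Ce^{-\alpha R'}.
\end{align*}
If $R\leq C_3\log(1/d)$, then $d\leq e^{-R/C_3}$. Taking for $R'$ a small fixed multiple of $R$, and using $m_R\leq m_{R'}$, we get \eqref{eq:exp} in this range. The remaining range is \eqref{eq:largeR}.
\end{proof}

\subsection{Extension of the Quillen metric}
We will use the following descent principle. Let $g:S\to B$ be a holomorphic map of reduced complex spaces, and let $u$ be a function on $B$ such that $u\circ g$ is locally \ho\ continuous. Then $u$ is \ho\ continuous on the image of any compact set $K\subset S$. Indeed, by \L ojasiewicz's inequality each $(s,s')\in K\times K$ is within $C\,{\rm dist}(g(s),g(s'))^\alpha$ of a point of $S\times_BS$, where the two values of $u\circ g$ agree.

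\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $S$ be a desingularization of $\cR$. The normalization of $\cR$ has the good quotient $\ol\cM$, so there is a surjective map $g:S\to\ol\cM$. By the Kempf-Ness theorem \cite[Chapter 8]{mfk}, a compact subset of $\cR$ meets all closed orbits. Its preimage in $S$ is compact and maps onto $\ol\cM$.

The universal quotient on $X\times S$ is flat, and its fibers are torsion-free and slope semistable. Let $e$ be a local frame of $\lambda$ on $\ol\cM$, and put $u=-\log\|e\|^2_{h^Q}$ over $\cM$. By Propositions \ref{pr:psh} and \ref{pr:quillen} and Theorem~\ref{th:local}, the function $u\circ g$ has a locally \ho\ continuous \psh\ extension $\Phi$. In particular $u$ is locally bounded. Since $\ol\cM$ is normal, $u$ extends as a \psh\ function. The \psh\ functions $u\circ g$ and $\Phi$ agree almost everywhere, hence everywhere. By descent $u$ is locally \ho\ continuous. The statement about the current follows from \eqref{eq:gamma}.
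\end{proof}

\begin{corollary}\label{co:vol}
Let $\cM_0$ be an irreducible component of $\cM$ of dimension $k$, and let $\ol\cM_0$ be the corresponding component of $\ol\cM$. Then
$$
{\rm vol}(\cM_0,\omega^{WP})=\frac{(\lambda^k\cdot\ol\cM_0)}{k!\,\gamma^k}\in\pi^{2k}\,\mathbb Q,
$$
where the numerator is the intersection number. The regular part of $\cM_0$ has finite \wp\ diameter.
\end{corollary}

\begin{proof}
Pull the current back to a desingularization of $\ol\cM_0$. Its potentials are bounded. So its Bedford-Taylor Monge-Amp\`ere measure puts no mass on proper analytic subsets, and its total mass is given by the cohomology class.

For the diameter we repeat an argument of Y.~Li \cite{yli}; see also \cite{gss}. Let $u$ be the \wp\ distance from a fixed point of the regular part. Then $|du|^2$ is bounded by a multiple of the trace of the current. As the potentials are \ho\ continuous, its integral over balls of radius $t$ is $O(t^{2k-2+\alpha})$. Proper analytic subsets are removable for $W^{1,2}$. By Morrey's lemma $u$ is \ho\ continuous on the desingularization, hence bounded.
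\end{proof}

\subsection{Degenerations to unstable sheaves}
\begin{theorem}\label{th:deg}
Let $S$ be a connected manifold and $\cE$ an $S$-flat coherent sheaf on $X\times S$, whose fibers over a dense Zariski open set $S'$ belong to $\cM$.

{\rm (i)} There is a modification $g:\wt S\to S$, with $\wt S$ smooth, on which the classifying map becomes a holomorphic map $j:\wt S\to\cM^{GM}$. The form $\gamma\, g^*\omega^{WP}$ extends to a closed positive current $T'$ with locally \ho\ continuous potentials.

{\rm (ii)} If all fibers are torsion-free, the curvature current $T=c_1(\lambda(\cE),h^Q)$ on $S$ satisfies
$$
g^*T=[D]+T'.
$$
Here $D$ is the divisor of the natural map $j^*\lambda\to g^*\lambda(\cE)$. It is effective, and its support is the preimage of the unstable locus. The Lelong numbers of $T$ are integers, and they are positive exactly at the unstable fibers. If $g$ is chosen so that $D$ has simple normal crossings, the Nadel ideal of $(h^Q)^t$ is $g_*\cO(K_{\wt S/S}-\lfloor tD\rfloor)$ for all $t>0$.
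\end{theorem}

\begin{proof}
Locally the family is induced from a Quot scheme, in which the classifying map is algebraic on a locally closed subscheme. So the closure of the graph in $S\times\cM^{GM}$ is analytic. Let $\wt S$ be a desingularization of it.

Let $e'$ be a local frame of $j^*\lambda$. By Theorem~\ref{th:main} the weight $\Phi'=-\log\|e'\|^2$ is locally bounded, so it extends as a \psh\ function. Take a desingularization of a component of $\wt S\times_{\cM^{GM}}\ol\cM$ that maps onto $\wt S$. There $\Phi'$ agrees with the pull-back of a \ho\ continuous \psh\ weight from $\ol\cM$. Descent proves (i).

In (ii), let $e$ be a local frame of $\lambda(\cE)$. By Proposition~\ref{pr:quillen} the weight $\Phi=-\log\|e\|^2$ extends as $2\pi\gamma\vp$ plus a pluriharmonic function. Over $S'$ write $e'=F\cdot g^*e$. Then $|F|^2=e^{\Phi\circ g-\Phi'}$ is locally bounded, so $F$ extends holomorphically. The identity
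$$
\Phi\circ g=\log|F|^2+\Phi'
$$
between \psh\ functions then holds everywhere. It gives the decomposition of $g^*T$ and, as $\Phi'$ is locally bounded, the Nadel ideals.

By Proposition~\ref{pr:psh}, and by Theorem~\ref{th:local} over a point, $\Phi(s)=-\infty$ exactly when $\cE_s$ is unstable. This identifies the support of $D$. Finally, we may assume that $g$ factors through the blow-up of a given point $s$. The Lelong number of $T$ at $s$ is then the multiplicity in $D$ of the strict transform of the exceptional divisor. This is an integer, and it is positive exactly when $\cE_s$ is unstable.
\end{proof}

\end{document}
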